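# Exponential lower bounds for low-depth arithmetic circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over every field, constant-depth arithmetic circuits for iterated matrix multiplication have size $2^{N^{\Omega(1)}}$, where $N$ is the number of variables. Homogeneity is not assumed. This solves an open problem of Amireddy, Garg, Kayal, Saha and Thankey [AGKST22], and extends OpenAI's recent bound for homogeneous depth five in characteristic zero [OAI26]. We show that the high-degree part of a small shallow circuit lies in an ideal with few "unbalanced" generators, and we bound the number of such generators from below using a weighted rank measure. We also obtain quasipolynomial hitting sets in characteristic zero and an exponential depth hierarchy over $\mathbb C$.

## 1 Introduction

Depth reduction shows that shallow arithmetic circuits have much of the power of general ones [Tav15, GKKS16]. A standard test of this power is $IMM_{n,d}$, the $(1,1)$ entry of a product of $d$ generic $n\times n$ matrices. Limaye, Srinivasan and Tavenas [LST21] proved superpolynomial lower bounds for it at every constant depth. Using shifted partials, [AGKST22] then showed that homogeneous formulas of product-depth $\Delta$ for $IMM_{n,d}$ have size at least
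$$2^{-O(d)}\cdot n^{\Omega(d^{2^{1-\Delta}})}. \tag{1}$$
For $\Delta\ge2$, the factor $2^{-O(d)}$ confines (1) to polylogarithmic degree, so the bound is at most quasipolynomial. This led to the following problem.

**Open Problem** ([AGKST22, Open Problem 1.2]). Find explicit polynomials whose constant-depth formulas need exponential size, meaning $2^{N^{\Omega(1)}}$.

OpenAI [OAI26] settled the case of homogeneous depth five in characteristic zero. Two questions remained.

**Question 1:** Do exponential bounds hold at every constant depth and over every field?

**Question 2:** Do they hold without homogeneity? The homogenization of [LST21] costs a factor $2^{O(\sqrt d)}$, which at larger depths exceeds the bounds one is trying to prove.

We answer both questions positively.

### 1.1 Our Results

Let $\kappa_{-1}=\kappa_0=0$ and $\kappa_{i+1}=\kappa_i+\kappa_{i-1}+1$. Thus $\kappa_1,\kappa_2,\ldots=1,2,4,7,12,20,\ldots$ are Fibonacci numbers minus one.

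**Theorem 1.1 (Lower bound for low-depth circuits).** *There is an absolute constant $c>0$ such that the following holds over every field, for all $2\le d\le n$ and $\Delta\ge1$. A circuit of product-depth $\Delta$ computing $IMM_{n,d}$ has size at least*
$$(nt/d)^{ct},$$
*where $t=d^{1/\kappa_{2\Delta}}$ for general circuits and $t=d^{1/\kappa_\Delta}$ for homogeneous circuits.*

**Remark 1.2.**

1. For constant $\Delta$, the bound is $n^{\Omega(t)}$ for all $d\le n$. In particular, $IMM_{n,n}$ needs size $n^{\Omega(n^{1/\kappa_{2\Delta}})}$.
2. The theorem implies (1), because $\kappa_\Delta\le 2^{\Delta-1}$ and $(d/t)^t\le 2^d$.
3. For general depth-three circuits the bound is $n^{\Omega(\sqrt d)}$, which is optimal in characteristic zero [GKKS16, Tav15]. For homogeneous depth five it is also $n^{\Omega(\sqrt d)}$. This gives the bound of [OAI26] over every field, with a worse constant.
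4. The exponents $1/\kappa_i$ are those that Bhargav, Dutta and Saxena [BDS22] obtained for at most logarithmic degree. What is new is that they hold up to degree $n$.

**Corollary 1.3.** *Over every field, circuits of product-depth $\Delta$ for the $m\times m$ determinant or permanent have size $2^{\Omega(m^{1/(2\kappa_{2\Delta})})}$.*

**Corollary 1.4.** *In characteristic zero, for each constant $\Delta$, circuits of depth $\Delta$ with at most $s$ wires and variables have explicit hitting sets of size $2^{(\log s)^{O_\Delta(1)}}$.*

The method also separates consecutive product-depths.

**Theorem 1.5 (Exponential depth hierarchy).** *For every $\Delta\ge 1$ there is an explicit family of $N$-variate polynomials over $\mathbb C$ that has circuits of product-depth $\Delta+1$ and size $N^{O_\Delta(1)}$, but needs size $2^{N^{\Omega_\Delta(1)}}$ at product-depth $\Delta$.*

Finally, at very low degree, our decomposition can be combined with OpenAI's Euclidean pricing theorem to improve the dependence on depth. No other result here uses that theorem.

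**Theorem 1.6 (Low degree).** *Let $n$ be large and $2\le d\le(\log n)^{1/3}$. A circuit of product-depth $\Delta$ for $IMM_{n,d}$ has size at least $\frac12 n^{t/(16\sqrt{\ln t})}$. Here $t=\lceil d^{1/\Delta}\rceil$ for homogeneous circuits over any field, and $t=\lceil d^{1/(2\Delta)}\rceil$ for general circuits in characteristic zero.*

For constant $\Delta$, divide and conquer (with [GKKS16, Tav15] in the general case) gives circuits of size $n^{O(t)}$. So only the factor $\sqrt{\ln t}$ is lost.

### 1.2 Techniques and proof overview

Give each variable the weight $1-\theta$ or $-\theta$, for a suitable irrational $\theta$. Call a polynomial *heavy* if all its monomials have the same weight and this weight is at least $T$ in absolute value.

**Step 1: Decomposition.** Let $u$ have low degree, and split it as $u_++u_-$ according to the sign of the weight. Weights cannot cancel inside a power of $u_+$ or of $u_-$, so the high-degree components of these powers are heavy. Modulo these few components, every power series in $u$ has low degree. A product gate is the exponential of a sum of logarithms, so it costs two such steps. We never expand a product over the partitions of its degree, and this avoids the cost of homogenization.

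**Step 2: The measure.** Following [OAI26], we let some variables act by lowering exponents and the others by raising them. Instead of taking the rank in one bidegree, we sum the ranks over all bidegrees with geometric weights. Dimension ratios then become exact, and multiples of heavy polynomials have exponentially small measure.

**Step 3: The hard polynomial.** We use a product of diagonal matrices of variables and Cauchy matrices. A leading-term argument bounds its measure from below by the expected population of a critical branching process. This works in every characteristic.

### 1.3 Prior Work

**Constant depth.** Unequal weights were introduced in [LST21], which also proved a superpolynomial depth hierarchy and gave subexponential identity tests. Our $\theta$ is a continued-fraction version of the parameters of [LST21, BDS22, AGKST22]. Lemma 3.3 uses the *residue* of [AGKST22]. The use of $\log$ and $\exp$ is a form of the Newton-identity argument of [SW01, LST21]. Forbes [For24] extended the superpolynomial bounds to all fields, and we use his idea of transferring a rank bound from characteristic zero.

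**Exponential bounds.** These were known for homogeneous depth four [KLSS17, KS17]. Over fixed finite fields they were known for depth three [GK98] and for restricted depth five [KS19, ABT26]. The closest work is [OAI26]. From it we take the commuting lowering and raising operators, the bound on a product through an intermediate space, and the balanced ordering of the matrices. Its analysis of $IMM$ uses trace moments over $\mathbb C$ and comparisons with geometric random variables. To our knowledge, no exponential bound was previously known for homogeneous depth above five, or for general depth three in characteristic zero.

**General circuits.** In November 2026, Anthropic and OpenAI proved superpolynomial lower bounds for unrestricted circuits. We know these works through the account of Raz [Raz26], who reports bounds up to $n^{\Omega(\log n/(\log\log n)^2)}$. Such bounds are quasipolynomial and cannot hold for $IMM$, so they do not imply Theorem 1.1. Theorem 1.6 is a short application of their method, and we claim no priority for it over those works.

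**Organization.** Section 2 defines the measure and Section 3 analyses a single product. Section 4 proves Theorem 1.1 and its corollaries. Sections 5 and 6 prove Theorems 1.5 and 1.6.

## 2 Preliminaries

### 2.1 Algebraic circuits

Sum and product gates have arbitrary positive fan-in. Wires carry scalars and may be repeated. The *size* is the number of gates, including input gates. The *product-depth* of a gate is the largest number of product gates on a path ending at it. A circuit is *homogeneous* if every gate computes a homogeneous polynomial. In the proofs we allow input gates to be affine forms.

### 2.2 Notations

We write $\log$ for the base-two logarithm of a number, and $\|a\|$ for the distance from a real number $a$ to $\mathbb Z$.

Fix an integer $T\ge1$. Set $(p_{-1},q_{-1})=(0,1)$ and $(p_0,q_0)=(1,2)$. For $i\ge0$ set
$$a_{i+1}=16Tq_{i-1},\qquad p_{i+1}=a_{i+1}p_i+p_{i-1},\qquad q_{i+1}=a_{i+1}q_i+q_{i-1}.$$
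The fractions $p_i/q_i$ are the convergents of the irrational number $\theta=[0;2,a_1,a_2,\ldots]$. The standard estimate for convergents gives
$$\frac1{2q_iq_{i+1}}<\Big|\theta-\frac{p_i}{q_i}\Big|<\frac1{q_iq_{i+1}}\qquad(i\ge-1).\tag{2}$$
Put $b_i=q_i/2$, so that $1=b_0<b_1<\cdots$. Since $q_{i+1}\le32Tq_{i-1}q_i$, induction gives
$$b_i\le(64T)^{\kappa_i}.\tag{3}$$

The variables are split as $\mathbf x=\mathbf y\sqcup\mathbf z$. A monomial of degree $i$ in $\mathbf y$ and $j$ in $\mathbf z$ has *bidegree* $(i,j)$ and *weight*
$$w=(1-\theta)i-\theta j=i-\theta(i+j).$$
Weight is additive, and a monomial of degree $m$ has $|w|\ge\|m\theta\|$. A *component* of a polynomial is its part of one bidegree. A bihomogeneous polynomial $g$ is *heavy* if $|w(g)|\ge T$.

### 2.3 The complexity measure

Let $M$ be the vector space with basis $\{[\alpha]:\alpha\in\mathbb N^{\mathbf x}\}$, bigraded by the sums of the $\mathbf y$- and $\mathbf z$-coordinates of $\alpha$. A variable $z\in\mathbf z$ acts on $[\alpha]$ by increasing $\alpha_z$ by one. A variable $y\in\mathbf y$ acts by decreasing $\alpha_y$ by one, and gives $0$ if $\alpha_y=0$. These operators commute, so $\mathbb F[\mathbf x]$ acts on $M$.

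Fix a real number $D>1$. Choose the coordinates $\alpha_x$ independently, with $\Pr[\alpha_x=j]=(1-\lambda_x)\lambda_x^j$. Here $\lambda_x=D^{\theta-1}$ for $x\in\mathbf y$ and $\lambda_x=D^{-\theta}$ for $x\in\mathbf z$. The probability of $\alpha$ depends only on its bidegree $(a,b)$. We call it the *mass* $\pi_{a,b}$.

**Definition 2.1 (The measure).** For a bigraded subspace $U$ of $M$ or of $\mathbb F^n\otimes M$, let
$$\operatorname{vol}(U)=\sum_{a,b}\pi_{a,b}\dim U_{a,b}.$$
For a bihomogeneous polynomial $g$, let $\mu(g)=\operatorname{vol}(gM)$.

Volume is monotone and subadditive, and $\operatorname{vol}(M)=1$. Acting by $g$ multiplies masses by exactly $D^{w(g)}$. Hence
$$\mu(g)\le\min\{1,D^{w(g)}\}.\tag{4}$$
Volume is multiplicative under tensor products. So $\mu$ is unaffected by unused variables, and $\mu(gh)=\mu(g)\mu(h)$ when $g$ and $h$ have disjoint variables.

**Lemma 2.2 (Few heavy generators imply small measure).** *Let $f$ be bihomogeneous with $|w(f)|\le1$. If $f$ lies in an ideal generated by $r$ heavy polynomials, then $\mu(f)\le rD^{1-T}$.*

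*Proof.* Write $f=\sum_{l\le r}g_lh_l$ with $g_l$ heavy. Taking components, we may assume that each nonzero $g_lh_l$ has the bidegree of $f$. Then one of $g_l,h_l$ has weight at most $1-T$. By commutativity, $g_lh_lM\subseteq g_lM\cap h_lM$. Now apply (4) and subadditivity. ∎

## 3 Structure of a product

Fix a degree $d\ge1$. Congruence *modulo a set $\mathcal G$* will mean congruence modulo the ideal generated by $\mathcal G$ and all monomials of degree above $d$. Power series in a polynomial with zero constant term are therefore well defined.

**Lemma 3.1 (Low degrees are unbalanced).** *If $i\ge0$ and $1\le m\le b_i$, then $\|m\theta\|\ge4Tm/b_{i+1}$.*

*Proof.* Let $\epsilon=|\theta-p_{i-1}/q_{i-1}|$. By (2), $m\epsilon<1/(2q_{i-1})$. So the distance from $m\theta$ to the lattice $q_{i-1}^{-1}\mathbb Z$ is exactly $m\epsilon$. This lattice contains $\mathbb Z$, so
$$\|m\theta\|\ge m\epsilon\ge\frac m{2q_{i-1}q_i}\ge\frac{8Tm}{q_{i+1}}=\frac{4Tm}{b_{i+1}}.\qquad∎$$

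**Lemma 3.2 (Power series in a low-degree polynomial).** *Let $u(0)=0$ and $\deg u\le b_i$. There is a set $\mathcal G_i(u)$ of at most $2d^3$ heavy polynomials such that, for every univariate power series $\Phi$, the series $\Phi(u)$ is congruent modulo $\mathcal G_i(u)$ to a polynomial of degree at most $b_{i+1}$.*

*Proof.* Write $u=u_++u_-$, collecting the monomials of positive and of negative weight. By Lemma 3.1, each monomial of $u_+$ satisfies $w\ge4T\deg/b_{i+1}$. Both sides are additive, so the same holds for each monomial of $u_+^a$. Every component of $u_+^a$ of degree above $b_{i+1}/2$ is therefore heavy. The same argument applies to $u_-^a$.

Let $\mathcal G_i(u)$ consist of these components of $u_+^a$ and $u_-^a$, for $1\le a\le d$ and degree at most $d$. For each $a$ there is at most one per bidegree, and there are at most $2d^2$ bidegrees.

Modulo $\mathcal G_i(u)$, each power of $u_+$ or $u_-$ has degree at most $b_{i+1}/2$. The lemma follows because $\Phi(u)$ is congruent to a linear combination of products $u_+^au_-^{a'}$. ∎

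**Lemma 3.3 (Products of homogeneous polynomials).** *Let $Q_1,\dots,Q_r$ be nonzero homogeneous polynomials of degree at most $b_i$. If their product has degree in $(b_{i+1},d]$, then it lies in an ideal generated by at most $2^{8T}(d+1)$ heavy polynomials.*

*Proof.* Choose $\epsilon_j\in(-\frac12,\frac12]$ congruent to $\theta\deg Q_j$ modulo $1$. By Lemma 3.1, $\sum_j|\epsilon_j|>4T$.

We group the factors into blocks. A factor with $|\epsilon_j|\ge\frac14$ is a block by itself. Among the remaining factors, repeatedly collect factors of one sign until their sum of $|\epsilon_j|$ reaches $\frac14$. Each block uses between $\frac14$ and $\frac12$ of the total, and less than $\frac12$ is left over. So there are at least $8T$ blocks.

Let $B_1,\dots,B_{8T}$ be the products of the factors in $8T$ of these blocks. Then $\|\theta\deg B_j\|\ge\frac14$. Hence $B_j=B_j^++B_j^-$, where the monomials of $B_j^+$ have weight at least $\frac14$ and those of $B_j^-$ have weight at most $-\frac14$.

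Expand $\prod_jB_j$ into $2^{8T}$ terms. Each term has $4T$ factors of the same sign. Their product is homogeneous and has at most $d+1$ components, all heavy. These components are the required generators. ∎

## 4 Lower bound for low-depth circuits

### 4.1 Decomposition of low-depth circuits

We state the first decomposition abstractly, since Section 6 also uses it.

**Lemma 4.1 (General circuits).** *Work in characteristic zero, and let $1=c_0\le c_1\le\cdots$. Suppose that for every $i$ and every $u$ with $u(0)=0$ and $\deg u\le c_i$, we are given a set $\mathcal G_i(u)$ of polynomials with zero constant term, modulo which every power series in $u$ has degree at most $c_{i+1}$.*

*Let $C$ be a circuit of size $s$ and product-depth $\Delta$ in which every gate has a nonzero constant term. Then, modulo a union of at most $2s$ of the sets $\mathcal G_i(u)$, the output of $C$ has degree at most $c_{2\Delta}$.*

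*Proof.* Process the gates in topological order, enlarging the set of generators as we go. For a gate $g$ of product-depth $\delta$ we find polynomials $\hat g$ and $\ell_g$ with
$$g\equiv\hat g,\quad\deg\hat g\le c_{2\delta},\qquad\qquad\ln\big(g/g(0)\big)\equiv\ell_g,\quad\deg\ell_g\le c_{2\delta+1}.$$
These congruences preserve constant terms. Once $\hat g$ is known, we obtain $\ell_g$ by adding the set $\mathcal G_{2\delta}(u)$ for $u=\hat g/g(0)-1$ and using the series $\ln(1+u)$.

It remains to find $\hat g$. For an input gate take $\hat g=g$. For a sum gate take the corresponding linear combination of the polynomials already found for its inputs. For a product gate with inputs $g_1,\dots,g_r$, listed with repetition, we have
$$g\equiv g(0)\exp(u),\qquad u=\ell_{g_1}+\dots+\ell_{g_r}.$$
Here $u(0)=0$ and $\deg u\le c_{2\delta-1}$. Adding $\mathcal G_{2\delta-1}(u)$ gives $\hat g$. At most two sets are added for each gate. ∎

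**Lemma 4.2 (Homogeneous circuits).** *Over any field, suppose a homogeneous circuit of size $s$ and product-depth $\Delta$ computes a polynomial $f$ of degree $d>b_\Delta$. Then $f$ lies in an ideal generated by at most $s2^{8T}(d+1)$ heavy polynomials.*

*Proof.* Let $J$ be generated by the polynomials from Lemma 3.3, applied with $i=\delta-1$ to every product gate of product-depth $\delta$ that satisfies its hypotheses. We show by induction that a gate of product-depth $\delta$ and degree in $(b_\delta,d]$ lies in $J$.

No input gate has such a degree. A sum gate is a linear combination of its inputs of the same degree, which lie in $J$. For a product gate, either some input has degree above $b_{\delta-1}$ and so lies in $J$, or Lemma 3.3 applies. ∎

### 4.2 Low-depth circuits have small measure

**Proposition 4.3.** *Over any field, let $f$ be bihomogeneous of degree $d$ with $|w(f)|\le1$. Suppose $f$ has a circuit of size $s$ and product-depth $\Delta$.*

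1. *If $d>b_{2\Delta}$, then $\mu(f)\le4sd^3D^{1-T}$.*
2. *If the circuit is homogeneous and $d>b_\Delta$, then $\mu(f)\le s2^{8T}(d+1)D^{1-T}$.*

*Proof.* Item 2 follows from Lemmas 4.2 and 2.2.

For Item 1, replace each wire label by a new indeterminate, and each input gate by an affine form with new indeterminate coefficients. Let $\Lambda$ be the set of these indeterminates. The new circuit has coefficients in $\mathbb Z[\Lambda]$, and we regard it as a circuit over $\mathbb Q(\Lambda)$. Every gate has a nonzero constant term, as one sees by setting all of $\Lambda$ to $1$.

Let $\tilde f$ be the component of its output in the bidegree of $f$. By Lemmas 3.2 and 4.1, the output has degree at most $b_{2\Delta}<d$ modulo at most $4sd^3$ heavy polynomials. Since these generators are bihomogeneous, we may take the component of that bidegree in the congruence. This shows that $\tilde f$ lies in the ideal they generate. Lemma 2.2 gives $\mu(\tilde f)\le4sd^3D^{1-T}$ over $\mathbb Q(\Lambda)$.

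A ring homomorphism $\mathbb Z[\Lambda]\to\mathbb F$ recovers the original circuit and sends $\tilde f$ to $f$. On each $M_{a,b}$, the matrix of $\tilde f$ has entries in $\mathbb Z[\Lambda]$ and specializes to the matrix of $f$. Vanishing minors remain zero, so its rank cannot increase. The measure is a nonnegative combination of these ranks with coefficients independent of the field. Thus $\mu(f)\le\mu(\tilde f)$. ∎

### 4.3 The hard polynomial

Assume that $\mathbb F$ is infinite. Let $G$ be an $n\times n$ Cauchy matrix, so that every square submatrix of $G$ is nonsingular. For $i\in[d]$ let $X_i=\operatorname{diag}(x_{i,1},\dots,x_{i,n})$.

Put the variables of $X_i$ in $\mathbf y$ if $\lfloor\theta i\rfloor>\lfloor\theta(i-1)\rfloor$, and in $\mathbf z$ otherwise. We call $i$ a *$\mathbf y$-layer* or a *$\mathbf z$-layer* accordingly. A product of one variable from each of the first $i$ layers has weight
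$$\omega_i=\lfloor\theta i\rfloor-\theta i\in(-1,0].$$
For $v\in[n]$ define
$$f_v=(X_dG\,X_{d-1}G\cdots X_1G)_{v,1}.$$
Each $f_v$ is bihomogeneous of degree $d$ and weight $\omega_d$. It is obtained from $IMM_{n,d}$ by replacing each variable with a scalar multiple of a variable. This substitution preserves size, product-depth and homogeneity.

Write $M=M_1\otimes\dots\otimes M_d$, with one factor for each layer. We attach a set $S(\alpha)\subseteq[n]$ to every tuple $\alpha$ of exponent vectors for the first $i$ layers. For the empty tuple the set is $\{1\}$. If $|S(\alpha)|=K$ and $\beta\in\mathbb N^n$ is an exponent vector for the next layer, put
$$S(\alpha,\beta)=\begin{cases}\{v\le K:\beta_v>0\}&\text{for a $\mathbf z$-layer},\\ \{v\le n:\text{fewer than $K$ of }\beta_1,\dots,\beta_{v-1}\text{ are positive}\}&\text{for a $\mathbf y$-layer}.\end{cases}$$
For $\alpha$ drawn from the distribution of Section 2.3, let $K_i$ be the size of the set attached to its first $i$ layers.

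**Lemma 4.4 (Leading terms).** $\sum_v\mu(f_v)\ge\mathbb E[K_d]$.

*Proof.* Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\mathbb F^n$. Define
$$U_0=\langle\mathbf e_1\rangle,\qquad U_i=X_iG\,(U_{i-1}\otimes M_i)\subseteq\mathbb F^n\otimes M_1\otimes\dots\otimes M_i.$$
These spaces are bigraded, and $U_d\subseteq\bigoplus_v\mathbf e_v\otimes f_vM$. It suffices to show that $\operatorname{vol}(U_d)\ge\mathbb E[K_d]$.

Order exponent vectors lexicographically in a $\mathbf z$-layer, and by the opposite order in a $\mathbf y$-layer. In both cases $x_{i,v}[\beta]>x_{i,v'}[\beta]$ whenever $v<v'$ and both are nonzero. Order tuples lexicographically, with the first layer most significant.

*Claim.* For $v\in S(\alpha)$, the space $U_i$ contains $\mathbf e_v\otimes[\alpha]$ plus a combination of terms with tuples strictly smaller than $\alpha$.

This is clear for $i=0$. For the inductive step, let $v\in S(\alpha,\beta)$ and $K=|S(\alpha)|$. There is an exponent vector $\beta^*$ with $x_{i,v}[\beta^*]=[\beta]$. Let
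$$V=\{v'<v:x_{i,v'}[\beta^*]\ne0\}.$$
For either type of layer, the definition of $S(\alpha,\beta)$ gives $|V|<K$. Hence the rows $V\cup\{v\}$ of $G$, restricted to the columns $S(\alpha)$, are linearly independent. Choose a vector $\mathbf c$ supported on $S(\alpha)$ with $(G\mathbf c)_v=1$ and $(G\mathbf c)_{v'}=0$ for $v'\in V$.

By induction, $U_{i-1}$ contains $\mathbf c\otimes[\alpha]$ plus smaller terms. Tensor this vector with $[\beta^*]$ and apply $X_iG$. Apart from terms whose first $i-1$ layers are smaller than $\alpha$, the result is
$$\sum_{v'}(G\mathbf c)_{v'}\;\mathbf e_{v'}\otimes[\alpha]\otimes x_{i,v'}[\beta^*].$$
The terms with $v'<v$ vanish. The term with $v'=v$ is $\mathbf e_v\otimes[\alpha,\beta]$, and those with $v'>v$ are smaller. This proves the claim.

Taking components, we may assume that the vectors in the claim are bihomogeneous. They have distinct leading terms, so they are linearly independent. Hence $\operatorname{vol}(U_d)\ge\sum_\alpha\Pr[\alpha]\,|S(\alpha)|=\mathbb E[K_d]$. ∎

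**Lemma 4.5 (The branching process).** *If $D^2\le n/2$, then $\mathbb E[K_d]\ge\frac1{2D}\,4^{-D^2d/n}$.*

*Proof.* Put $m_i=nD^{\omega_i}\in(n/D,n]$ and $r_i=m_i/m_{i-1}$. Given the earlier layers, with $K_{i-1}=K$, the variable $K_i$ is distributed as $\min\{n,K'\}$, where $K'$ is as follows.

- In a $\mathbf z$-layer, $r_i=D^{-\theta}$ and $K'$ is binomial with parameters $K$ and $r_i$. Its mean is $Kr_i$ and its variance is at most $Kr_i$.
- In a $\mathbf y$-layer, $r_i=D^{1-\theta}$ and $K'$ is the number of trials needed for $K$ successes of probability $1/r_i$. Its mean is $Kr_i$ and its variance is at most $Kr_i^2$.

Let $\xi=K/m_{i-1}\le D$ and $\xi'=K'/m_i$. In both cases
$$\mathbb E\xi'=\xi,\qquad\operatorname{Var}\xi'\le\frac{\xi}{\min\{m_{i-1},m_i\}}\le\frac{\xi D}n.$$

Define $\Psi(\xi)=1-\max\{1-\xi,0\}^2$ for $\xi\ge0$. Its derivative is $2$-Lipschitz, and $\min\{\xi,1\}\le\Psi(\xi)\le2\xi$. In particular $\xi\le D\Psi(\xi)$ for $\xi\le D$. Since $m_i\le n$ and $\Psi$ is constant on $[1,\infty)$, truncating $K'$ at $n$ does not change $\Psi(K'/m_i)$. Taylor's inequality now gives, conditionally on the earlier layers,
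$$\mathbb E\,\Psi(K_i/m_i)=\mathbb E\,\Psi(\xi')\ge\Psi(\xi)-\operatorname{Var}\xi'\ge\Big(1-\frac{D^2}n\Big)\Psi(\xi).$$

Initially $\Psi(K_0/m_0)\ge1/n$. Iterating,
$$\mathbb E[K_d]\ge\frac{m_d}2\,\mathbb E\,\Psi(K_d/m_d)\ge\frac1{2D}\Big(1-\frac{D^2}n\Big)^d.$$
Finally, $1-x\ge4^{-x}$ for $0\le x\le\frac12$. ∎

### 4.4 Putting everything together: the low-depth lower bound

*Proof of Theorem 1.1.* Extending the field, we may assume it is infinite. Let $h=2\Delta$ for general circuits and $h=\Delta$ for homogeneous circuits, so that $t=d^{1/\kappa_h}$. Put $R=nt/d$, and note that $t\le R\le n$. The size $s$ is at least $n$, because $IMM_{n,d}$ depends on at least $n$ variables.

Let $t_0=2^{2304}$. If $t<t_0$, then $s\ge R\ge R^{t/t_0}$. So assume $t\ge t_0$, and set
$$T=\lceil t/64\rceil-1\ge t/128,\qquad D=R^{1/3}.$$
By (3), $b_h<t^{\kappa_h}=d$. Also $D^2\le n/2$ and $D^2d/n\le t$.

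By Lemmas 4.4 and 4.5, some $f_v$ has measure at least $4^{-t}/(2nD)$. In both the general and the homogeneous case, Proposition 4.3 gives
$$\frac{4^{-t}}{2nD}\le4sd^3\,2^{8T}D^{1-T}.$$
Using $d\le n$ and $R\ge t_0$, we obtain
$$s\ge\frac{R^{t/384}}{n^7\,2^{3t}}\ge\frac{R^{t/768}}{n^7}.$$
Since $s\ge n$, this yields $s^8\ge R^{t/768}$. The theorem holds with $c=1/t_0$. ∎

*Proof of Corollary 1.3.* The polynomial $IMM_{n,n}$ has an algebraic branching program with $O(n^2)$ vertices. It is therefore a projection of a determinant, and of a permanent, of order $O(n^2)$ [Val79]. Apply Theorem 1.1. ∎

*Proof of Corollary 1.4.* We use the generator of Kabanets and Impagliazzo [KI04]. That exponential hardness suffices for this purpose was pointed out in [BKRRSS25]. We need Theorem 1.1 of that paper: in characteristic zero, every factor of an $N$-variate polynomial of degree $e$ with a depth-$\Delta$ circuit of size $s$ has a circuit of depth $\Delta+O(1)$ and size $\operatorname{poly}(s,e,N)$.

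Let $s$ be large. Take $f=IMM_{n,n}$ with $n=\lceil(\log s)^A\rceil$, where $A$ is a large constant depending on $\Delta$. Choose sets $S_1,\dots,S_s$ of size $n^3$, in a universe of $O(n^6)$ new variables, with pairwise intersections of size at most $\log s$. Graphs of polynomials of degree at most $\log s$ over a prime field of size $\Theta(n^3)$ give such sets.

Suppose a nonzero circuit vanishes under the substitution $x_i\mapsto f(S_i)$. Substitute one variable at a time, and let $i$ be the first step that gives zero. In the preceding polynomial, fix all variables except $x_i$ and those in $S_i$, keeping it nonzero. Each $f(S_j)$ with $j<i$ becomes a multilinear polynomial with at most $s$ monomials.

We obtain a nonzero multiple of $x_i-f(S_i)$ of depth $\Delta+2$, with size and degree $s^{O_\Delta(1)}$. So $f$ has a circuit of depth $\Delta+O(1)$ and size $s^{O_\Delta(1)}$. For large $A$ this contradicts Theorem 1.1.

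The substituted polynomial is thus nonzero. It has degree at most $ns^\Delta$ in $O(n^6)$ variables, so a grid of side $ns^\Delta+1$ gives the hitting set. ∎

## 5 An exponential depth hierarchy

In this section $\mathbb F=\mathbb C$ and $D=2$. Define the *defect* of a bihomogeneous polynomial $g$ by
$$\operatorname{def}(g)=1-\frac{\mu(g)}{\min\{1,2^{w(g)}\}}.$$
This is the volume of the cokernel of $g$ if $w(g)\ge0$, and of its kernel if $w(g)\le0$.

### 5.1 Powers and sums have small defect

**Lemma 5.1.** *Let $g$ be bihomogeneous of weight $w$.*

1. *If $a|w|\le1$, then $\operatorname{def}(g^a)\le2a\operatorname{def}(g)$.*
2. *Suppose $|w|\le1$, $\mu(g)\ge1/16$, and $g$ has positive degree in both $\mathbf y$ and $\mathbf z$. Then the sum of $W$ copies of $g$ on disjoint variables has defect at most $C_0/\sqrt W$, for an absolute constant $C_0\ge1$.*

*Proof.* For Item 1, let $0\le j<a$. If $w\ge0$, then $g^j$ maps $M/gM$ onto $g^jM/g^{j+1}M$. If $w\le0$, it embeds $\ker g^{j+1}/\ker g^j$ in $\ker g$. In both cases masses change by a factor of at most $2$. Sum over $j$.

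For Item 2 we use the $\mathfrak{sl}_2$ method (see [Pro82]). The space $M$ is a direct sum of finite-dimensional bigraded subspaces on which $g$ is nilpotent. Choose a bihomogeneous Jordan basis. In a chain $m,gm,\dots,g^{\ell-1}m$, give $g^jm$ the *height* $2j-\ell+1$. Each chain is then an irreducible $\mathfrak{sl}_2$-module with raising operator $g$.

On $M^{\otimes W}$, heights add, and the raising operator is the sum of the $W$ copies of $g$. As in any direct sum of finite-dimensional $\mathfrak{sl}_2$-modules, it maps height $k$ to height $k+2$ injectively for $k\le-1$ and surjectively for $k\ge-1$.

Let $\nu(k)$ be the volume at height $k$. If $w\ge0$, the cokernel has volume
$$\sum_{k\le0}\big(\nu(k)-2^w\nu(k-2)\big)\le\nu(0)+\nu(-1).$$
If $w\le0$, the kernel has volume
$$\sum_{k\ge0}\big(\nu(k)-2^{-w}\nu(k+2)\big)\le\nu(0)+\nu(1).$$

Now $\nu$ is the law of a sum of $W$ independent copies of the height of a Jordan basis vector drawn according to mass. Pair each basis vector in $gM$ with its predecessor. These vectors have total mass at least $1/16$. The two members of a pair have different heights and masses within a factor $2$, and each vector is in at most two pairs. So no single height has probability above $1-1/64$.

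The Kolmogorov–Rogozin inequality [Rog61] states that a sum of $W$ independent integer variables, each with all atoms at most $1-\eta$, has all atoms $O(1/\sqrt{\eta W})$. Item 2 follows. ∎

### 5.2 Putting everything together: the hierarchy

*Proof of Theorem 1.5.* Let $h=2\Delta$, let $T$ be large, and put $W=\lceil(4C_0q_h)^2\rceil$ and $a_0=1$. Let $P_{-2}$ be a $\mathbf y$-variable and $P_{-1}$ a $\mathbf z$-variable. Define
$$P_i=\sum_{j=1}^W\big(P_{i-1}^{(j)}\big)^{a_i}\,P_{i-2}^{(j)}\qquad(0\le i\le h),$$
where all $2W$ copies use disjoint variables. The hard polynomial is $P_h$. Its number of variables satisfies $T\le N\le(2W)^{h+1}=T^{O_\Delta(1)}$.

*Lower bound.* For $i\ge-1$, the polynomial $P_i$ has degree $q_i$ and $\mathbf y$-degree $p_i$. By (2), $|w(P_i)|<1/q_{i+1}\le1/a_{i+1}$.

We claim that $\operatorname{def}(P_i)\le1/(4q_h)$ for all $i\le h$. The two initial variables have defect zero. Inductively, Item 1 of Lemma 5.1 gives $\operatorname{def}(P_{i-1}^{a_i})\le\frac12$. Both factors in a summand of $P_i$ therefore have measure at least $\frac14$, and the summand has measure at least $\frac1{16}$. Item 2 and the choice of $W$ prove the claim.

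Thus $\mu(P_h)\ge\frac14$ and $\deg P_h=q_h>b_{2\Delta}$. By Proposition 4.3, a circuit of product-depth $\Delta$ for $P_h$ has size at least $2^T/(32q_h^3)=2^{N^{\Omega_\Delta(1)}}$.

*Upper bound.* By interpolation, $A^aB$ is a linear combination of $a+2$ powers $(A+\lambda B)^{a+1}$. So $P_{i+1}=\sum_l\gamma_lL_l^r$, with polynomially many linear forms $L_l$ in copies of $P_{i-1}$ and $P_i$.

We now use Saxena's identity [Sax08]. If $E$ is the exponential series truncated at degree $a$, then $P_{i+1}^a/a!$ is the coefficient of $\tau^a$ in $\prod_lE(\tau\gamma_lL_l^r)$. Extract this coefficient by interpolation, and factor each $E(\tau\gamma_lL_l^r)$ over $\mathbb C$ into affine functions of $L_l$.

It follows that both $P_{i+1}$ and $P_{i+2}$ have polynomial-size $\Sigma\Pi\Sigma$ circuits in copies of $P_{i-1}$ and $P_i$. Starting from $(P_{-2},P_{-1})$, we reach $P_{2\Delta}$ with $\Delta+1$ product layers and size $T^{O_\Delta(1)}$. ∎

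## 6 Near-optimal bounds at low degree

A *placement* of a tensor assigns each index to a site in a Euclidean space. For a finite set $S$ of sites, let
$$\operatorname{mw}(S)=\sqrt{2\pi}\;\mathbb E\max_{v\in S}\langle\gamma,v\rangle,$$
where $\gamma$ is a standard Gaussian vector. For two sites this is their distance. For $r\ge2$ sites of norm at most $\rho$, it is at most $4\rho\sqrt{\ln r}$.

**Fact 6.1** (Euclidean pricing theorem of OpenAI, as stated in [Raz26, Theorem 2]). *Over any field, placed tensors can be assigned prices $H$, with $H(0)=-\infty$, such that:*

1. *Prices add under tensor products.*
2. *Applying a linear map to the indices at each site does not increase the price. Sites carrying only a scalar factor may be dropped.*
3. *The diagonal tensor $\sum_{a=1}^m\mathbf e_a\otimes\dots\otimes\mathbf e_a$ on distinct sites $S$ has price $\operatorname{mw}(S)\log m$.*
4. *A sum of $m$ tensors with the same format and placement on $S$ has price at most their maximum price plus $\operatorname{mw}(S)\log m$.*

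A diagonal tensor on two sites is called a *wire*. The *set-multilinear part* of a polynomial is its part of degree one in each of the $d$ matrices. We set to zero the variables that do not occur in $IMM_{n,d}$. The next proof adapts the wire construction in [Raz26, Section 5], which is credited there to OpenAI.

**Lemma 6.2 (Sums of $t$-fold products).** *Let $n$ be large and $2\le t\le d\le(\log n)^{1/3}$. Suppose $IMM_{n,d}$ is the set-multilinear part of $\sum_{i=1}^mQ_{i,1}\cdots Q_{i,t}$, where every $Q_{i,j}$ has zero constant term. Then $m\ge n^{t/(16\sqrt{\ln t})}$.*

*Proof.* For $k\in[d-1]$, place the column index of matrix $k$ at $\mathbf e_k\in\mathbb R^{d-1}$, and the row index of matrix $k+1$ at $-\mathbf e_k$. The coefficient tensor of $IMM_{n,d}$ is a product of $d-1$ wires of length $2$. Its price is $2(d-1)\log n$.

This tensor is also a sum of at most $t^d$ tensors
$$\sum_{i\le m}Q_{i,1}[S_1]\otimes\dots\otimes Q_{i,t}[S_t],\tag{5}$$
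one for each ordered partition of $[d]$ into nonempty sets $S_1,\dots,S_t$. Here $Q[S]$ is the part of $Q$ of degree one in the matrices in $S$ and degree zero in the others.

Fix a partition. Each $S_j$ is a nonempty proper subset of $[d]$, so it owns a site $v_j$ without owning $-v_j$. The $v_j$ are distinct. Put a diagonal tensor of dimension $m$ on the auxiliary sites $v_j/d$. Join $v_j/d$ to every site owned by $S_j$ by a wire of dimension $n$. Contracting at $v_j/d$ with the coefficients of the $Q_{i,j}[S_j]$ produces (5).

The wire from $v_j/d$ to $v_j$ has length $1-1/d$. Every other wire has length at most $1+1/(2d^2)$. The total length is therefore at most $2(d-1)-t/(2d)$. By Fact 6.1,
$$2(d-1)\log n\le\Big(2(d-1)-\frac t{2d}\Big)\log n+\frac4d\sqrt{\ln t}\,\log m+4d\sqrt{\ln 2d}\,\log t.$$
For large $n$, the last term is at most $\frac t{4d}\log n$. Rearranging proves the lemma. ∎

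*Proof of Theorem 1.6.* First consider a homogeneous circuit of size $s$. Let $J$ be generated by its product gates with at least $t$ nonconstant inputs, counted with repetition. The induction of Lemma 4.2 shows that every gate of product-depth $\delta$ and degree above $(t-1)^\delta$ lies in $J$. Since $d>(t-1)^\Delta$, the output lies in $J$. Absorbing extra factors and cofactors into the last factor of each generator, we can apply Lemma 6.2 with $m\le s$.

For a general circuit in characteristic zero, discard the gates that compute zero. Translate the variables so that every remaining gate has a nonzero constant term. This leaves the set-multilinear part of the output unchanged.

Apply Lemma 4.1 with $c_i=(t-1)^i$ and $\mathcal G_i(u)=\{u^t\}$. Since $d>(t-1)^{2\Delta}$, the polynomial $IMM_{n,d}$ is the set-multilinear part of a sum $\sum_{l\le2s}u_l^th_l$ with $u_l(0)=0$. Lemma 6.2 applies with $m\le2s$. ∎

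## 7 Conclusion

Theorem 1.1 removes the restriction to low degree from constant-depth lower bounds, over every field and without homogeneity. Its exponent still decays exponentially with the depth. Theorem 1.6 has nearly the right exponent, but only at very low degree. We do not know how to obtain both properties together.

**Problem 1.** Prove a lower bound of $2^{n^{\Omega(1/\Delta)}}$ for circuits of product-depth $\Delta$ computing $IMM_{n,n}$.

Our hitting sets and our hierarchy both use characteristic zero.

**Problem 2.** Extend Corollary 1.4 and Theorem 1.5 to small characteristic.
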